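\documentclass[a4paper,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cont}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hh}{\mathfrak{h}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Br}{Br}
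\DeclareMathOperator{\im}{Im}

\title[The density property for real rational varieties]{The density property for real algebraic manifolds and its failure for rational threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There are rational real threefolds on which all birational diffeomorphisms preserve a non-constant function. Hence the transitivity and approximation theorems for real rational surfaces do not extend to dimension three. We also prove that approximation does hold, in every dimension at least three, for compact homogeneous spaces and for varieties that are covered by large charts.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to decide whether the diffeomorphisms of a real rational variety can always be approximated by birational ones, as they can on a surface. We give a counterexample in dimension three, and we prove the approximation for large classes of varieties of arbitrary dimension.

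\smallskip

By a \emph{real algebraic manifold} we mean a compact, connected, non-singular real algebraic set $X$. It is \emph{rational} if its function field $\RR(X)$ is purely transcendental over $\RR$. A map is \emph{regular} if it is given by quotients of polynomials whose denominators have no zeros on $X$. The regular maps $X \to X$ with a regular inverse are called \emph{birational diffeomorphisms}, and they form a group $\Aut(X)$. We borrow the following term from complex analysis.

\begin{definition}
A real algebraic manifold $X$ has the \emph{density property} if the closure of $\Aut(X)$ in the $\cont^\infty$-topology contains the identity component $\Diff_0(X)$ of the diffeomorphism group.
\end{definition}

Surfaces are well understood. Following work of Biswas and Huisman \cite{BH}, Huisman and Mangolte \cite{HM} proved that $\Aut(X)$ acts $m$-transitively, for all $m$, on every rational surface, and they asked whether it is dense in $\Diff(X)$. This was confirmed by Koll\'ar and Mangolte \cite{KM}. Geometrically rational surfaces were treated by Blanc and Mangolte \cite{BM}.

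Much less is known in higher dimensions. Results of Lukacki\u{\i} \cite{Lu} yield the density property for spheres and tori, see \cite{KM}, and $\Aut(S^n)$ is $m$-transitive for $n \geq 2$, see \cite[Remark 16]{Ma}. Koll\'ar and Mangolte left open what happens for other rational varieties. Our first result shows that density and transitivity both fail.

For an odd $p \geq 3$ and an integer $q$ prime to $p$, let $X_{p,q}$ be the quotient of $S^3 = \{ |z|^2 + |w|^2 = 1 \}$ by the maps $(z,w) \mapsto (\zeta z, \zeta^q w)$, $\zeta^p = 1$. It is a rational real algebraic manifold diffeomorphic to the lens space $L(p,q)$, see Section \ref{secequations}.

\begin{theorem}
\label{thmlens}
There is a number $p_0$ with the following property. If $p > p_0$ is odd, $q$ is prime to $p$, and
\begin{equation}
\label{eqcondition}
a q \not\equiv \pm b \pmod p \qquad \text{for all } 1 \leq a, b \leq 9,
\end{equation}
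then every birational diffeomorphism of the rational threefold $X_{p,q}$ preserves the function $|zw|^2$. In particular, $\Aut(X_{p,q})$ has no dense orbit.
\end{theorem}

Condition \eqref{eqcondition} holds, for example, if $q = 10$ and $p > 100$. The failure of density cannot be repaired by choosing another algebraic model, since the obstruction is topological:

\begin{theorem}
\label{thmtop}
There is a finite set $\cE$ of closed $3$-manifolds with the following property. Let $M \notin \cE$ be a closed, connected, orientable, irreducible $3$-manifold that has no Seifert fibration with all multiplicities at most $9$. Then no real algebraic manifold diffeomorphic to $M$ has the density property.
\end{theorem}

For the positive results we need a condition that is stronger than rationality.

\begin{definition}
A \emph{standard model} is a finite product of real projective spaces and spheres. A \emph{large chart} of $X$ is a regular birational map $\varphi \colon X \to Y$ to a standard model. Its \emph{domain} is the set of points where $d\varphi$ is invertible. We say that $X$ is \emph{covered by large charts} if these domains cover $X$.
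\end{definition}

\begin{theorem}
\label{thmdensity}
A real algebraic manifold of dimension $n \geq 3$ has the density property if it is covered by large charts, or if it is a homogeneous space of a compact connected Lie group.
\end{theorem}

\begin{cor}
\label{corexamples}
In dimension $n \geq 3$, the following have the density property: compact connected Lie groups, Grassmannians and flag manifolds, the lens spaces $X_{p,1}$, all iterated blow-ups of $S^n$ or $\RP^n$ in points, and the moduli space $\overline{M}_{0,n+3}(\RR)$ of stable rational curves with real marked points.
\end{cor}

The same method shows that the obstruction in Theorem \ref{thmlens} is invisible at any finite order of differentiability. Call a $\cont^k$-diffeomorphism \emph{birational} if it agrees with a birational map on a dense Zariski-open set.

\begin{theorem}
\label{thmfinite}
Let $1 \leq k < \infty$. Every element of $\Diff_0(X_{p,q})$ is a $\cont^k$-limit of birational $\cont^k$-diffeomorphisms.
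\end{theorem}

The proofs of Theorems \ref{thmdensity} and \ref{thmfinite} carry over to the real setting the method that Andrist \cite{An} used for Gizatullin surfaces. One covers the variety by large charts, extends flows from each chart after multiplying by a high power of a first integral, and generates a submodule with the bracket formula of Kaliman and Kutzschebauch \cite{KK}. Our substitutes for complete flows are variants of the twisting maps of \cite{BH, HM}.

Theorems \ref{thmlens} and \ref{thmtop} need other tools. They rest on Koll\'ar's work on real threefolds \cite{Ko2, Ko3}. We connect two fibrations by a chain as in the Sarkisov program of Hacon and McKernan \cite{HMc}, and we restrict this chain by the boundedness of Fano varieties, an idea used by Blanc, Lamy and Zimmermann \cite{BLZ} for Cremona groups. We obtain no explicit value of $p_0$, and we do not know whether there are similar examples in dimension greater than three.

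\bigskip
Section \ref{secequations} describes the varieties $X_{p,q}$. We construct automorphisms in large charts in Section \ref{seccharts}, prove transitivity in Section \ref{sectrans}, and find a submodule in Section \ref{secsubmod}. The positive results follow in Section \ref{secdensity}. Section \ref{secchains} contains the birational geometry, from which we deduce Theorems \ref{thmlens} and \ref{thmtop} in Section \ref{secgeom}.

\section{Defining Equations}
\label{secequations}

We write $\cR(X)$ for the ring of real-valued regular functions on $X$. A \emph{completion} of $X$ is a smooth projective variety $\cX$ over $\RR$ with a biregular identification $\cX(\RR) = X$. Completions exist by resolution of singularities. Finitely many rational maps to projective varieties that are regular along $X$ become morphisms on a suitable completion, because their indeterminacy is resolved by blowing up centres without real points.

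A homogeneous space of a compact Lie group always carries its canonical algebraic structure, whose polynomial functions are the representative functions. It is thus an orbit in a linear representation.

Consider the real affine quadric
\[
z \bar z + w \bar w = 1,
\]
where $z, \bar z, w, \bar w$ are independent coordinates over $\CC$. The group $\ZZ/p$ acts freely on its complex points with weights $(1,-1,q,-q)$, so the quotient is smooth. We let $X_{p,q}$ be the real locus of the quotient. An orbit that is stable under conjugation has odd cardinality and hence contains a real point. Therefore $X_{p,q} = S^3/(\ZZ/p) = L(p,q)$. We put
\[
t = z \bar z \in \cR(X_{p,q}).
\]

\begin{lemma}
\label{lemrational}
The manifold $X_{p,q}$ is rational. Each of its open subsets $\{z \neq 0\}$ and $\{w \neq 0\}$ is biregular to the complement of a great circle in $S^3$.
\end{lemma}
\begin{proof}
Adding $p$ to $q$ if necessary, we may assume that $q$ is even. The map
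\begin{equation}
\label{eqpsi}
\psi(z,w) = (z', w') = \left( \frac{z^p}{t^{(p-1)/2}}, \; \frac{w \bar z^{\,q}}{t^{q/2}} \right)
\end{equation}
satisfies
\begin{equation}
\label{eqconics}
z' \bar z' = t, \qquad w' \bar w' = 1 - t.
\end{equation}
It maps the part $\{t \neq 0\}$ of the complex quadric onto itself, and its fibres there are exactly the orbits of $\ZZ/p$. So it identifies the quotient of this part with the part itself. For $\{w \neq 0\}$ we exchange $z$ and $w$, which replaces $q$ by its inverse modulo $p$.
\end{proof}

\begin{lemma}
\label{lemseifert}
If $p$ is odd and \eqref{eqcondition} holds, then every Seifert fibration of $L(p,q)$ has a fibre of multiplicity at least $10$.
\end{lemma}
\begin{proof}
The orbifold fundamental group of the base is a quotient of $\ZZ/p$, hence cyclic of odd order. So the base is a sphere with at most two cone points, and $L(p,q)$ is the union of two fibred solid tori. On their common boundary, the meridians satisfy $\mu_2 = q' \mu_1 + p \lambda$ for a longitude $\lambda$. By the classification of lens spaces, $q' \equiv \pm q^{\pm 1} \pmod p$. If $F$ is the class of a fibre, the two cores have multiplicities $m_i = |F \cdot \mu_i| \geq 1$. Hence $m_2 \equiv \pm q^{\pm 1} m_1 \pmod p$, and \eqref{eqcondition} gives $\max(m_1, m_2) \geq 10$.
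\end{proof}

\section{Large charts}
\label{seccharts}

A standard model $Y$ is the real locus of a product $\cY$ of projective spaces and quadrics. We regard $S^1$ as $\RP^1$. An ideal $I \subseteq \cR(Y)$ is called \emph{thin} if it is induced by the ideal sheaf of a closed subscheme $\Sigma \subset \cY$ of codimension at least two, defined over $\RR$.

A large chart $\varphi \colon X \to Y$ determines a thin ideal. Indeed, embed a completion $\cX$ in projective space and let $\Sigma$ be the base scheme of the linear system without fixed part that defines $\varphi^{-1} \colon \cY \dashrightarrow \cX$. The blow-up of $\Sigma$ is the closure of the graph of $\varphi$. Since $\varphi$ is regular along $X$, \emph{the real locus of this blow-up is biregular to $X$}. By Zariski's main theorem, $\varphi$ identifies its domain with $Y \setminus \Sigma$.

\begin{lemma}
\label{lemexamples}
The iterated blow-ups of $S^n$ or $\RP^n$ in points, and the spaces $\overline{M}_{0,n+3}(\RR)$, are covered by large charts.
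\end{lemma}
\begin{proof}
Stereographic projection identifies the blow-up of $S^n$ in a point with $\RP^n$. Being homogeneous, $\RP^n$ is therefore covered by large charts with target $S^n$. Assume that $X$ is covered by such charts and let $\tilde X$ be its blow-up in $x$. Composition with $\tilde X \to X$ gives charts at all points off the exceptional divisor. A chart at $x$ induces a regular birational map $\tilde X \to \RP^n$ that is a local isomorphism along the exceptional divisor, and we compose it with the charts of $\RP^n$.

For the moduli spaces we use induction, starting from $\overline{M}_{0,4} = \PP^1$. Given a point of $\overline{M}_{0,r+1}(\RR)$, choose a marked point on an end component of the curve. Forgetting it exhibits our point as a smooth point of a fibre of the universal curve $\overline{M}_{0,r+1} \to \overline{M}_{0,r}$. Choose three of the other marked points whose projections to the component of this fibre through our point are distinct. The cross-ratio of the four marked points is an isomorphism on that component. So the resulting birational morphism $\overline{M}_{0,r+1} \to \overline{M}_{0,r} \times \PP^1$ is a local isomorphism at our point.
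\end{proof}

A \emph{circle action} on a real algebraic manifold $Y$ is an effective action of $S^1 \subset \CC$ that is linear for some biregular embedding $Y \subset \RR^N$. We denote its generator, of period $2\pi$, by $V$. A function $v \colon Y \to \CC$ has \emph{weight} $j$ if $v(\lambda \cdot y) = \lambda^j v(y)$. By Weierstrass approximation and averaging, every smooth function of weight $j$ is a $\cont^\infty$-limit of polynomials of weight $j$.

\begin{lemma}
\label{lemtwist}
Let $v$ be a smooth function of weight $0$ or $1$ with $|v| < 1$. Then
\[
\Phi_v(y) = \frac{1 + \overline{v(y)}}{1 + v(y)} \cdot y
\]
is a diffeomorphism of $Y$, which belongs to $\Aut(Y)$ if $v$ is regular. Moreover,
\begin{equation}
\label{eqderivative}
\frac{d}{ds}\Big|_{s=0} \Phi_{sv} = -2 \im(v) \, V.
\end{equation}
\end{lemma}
\begin{proof}
For weight $0$ the inverse is $\Phi_{\bar v}$. For weight $1$ we have
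\[
1 - v \circ \Phi_v = 1 - \frac{v + |v|^2}{1+v} = \frac{1 - |v|^2}{1+v},
\]
which shows that the inverse is $\Phi_{-v}$. The derivative of $(1 + s \bar v)/(1 + s v)$ at $s = 0$ is $-2i \im v$.
\end{proof}

\begin{lemma}
\label{lemextend}
Let $\varphi \colon X \to Y$ be a large chart with ideal $I$. Fix a circle action on $Y$, an invariant $f \in I$, and a regular function $v$ of weight $0$ or $1$. For small real $s$, the map $\Phi_{sfv}$ extends from $Y \setminus \Sigma$ to an element of $\Aut(X)$ that depends smoothly on $s$.
\end{lemma}
\begin{proof}
The multiplier of $\Phi = \Phi_{sfv}$ is congruent to $1$ modulo $I \otimes \CC$. Hence $r \circ \Phi - r \in I$ for the coordinates $r$ of a linearizing embedding, and therefore for all $r \in \cR(Y)$. The same holds for $\Phi^{-1}$. Thus $\Phi^\ast I = I$, and $\Phi$ lifts to a biregular map of the real locus of the blow-up of $I$, which is $X$. For the dependence on $s$ we apply this argument on $Y \times \RR$, with $s$ replaced by the small regular function $\varepsilon s/(1+s^2)$.
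\end{proof}

\section{Transitivity}
\label{sectrans}

To use Lemma \ref{lemextend} we need first integrals in the ideal $I$. The next proposition provides them. It is a real counterpart of the Gromov--Winkelmann theorem, compare \cite{FKZ}.

\begin{proposition}
\label{propspan}
Let $I$ be a thin ideal on a standard model $Y$ of dimension $n \geq 2$.
\begin{enumerate}
\item Every circle action on $Y$ has a non-zero invariant in $I$.
\item Let $y \in Y \setminus \Sigma$. The circle actions that are free at $y$ and have an invariant $f \in I$ with $f(y) \neq 0$ have generators that span $T_y Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) There are $n-1$ algebraically independent invariant polynomials. Since $\dim \Sigma \leq n-2$, some non-zero polynomial in them lies in $I$.

(2) By homogeneity we may choose the position of $y$ in each factor. On a factor $\RP^1$ we take the free action by rotations. On a factor $\RP^m$ or $S^m$ with $m \geq 2$ we rotate the first two coordinates, and we place $y$ at $[1:0:1:0:\dots:0]$ or at $(1,0,\dots,0)$, respectively. Let $V$ generate the diagonal action. It is free at $y$.

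In suitable complex homogeneous coordinates, $\lambda \in \CC^\ast$ acts on the factors by $[\lambda a : c]$ or by $[\lambda a : b : \lambda^{-1} c]$, where the scalars $a$ and $c$ do not vanish at $y$. Hence the action extends to a morphism
\begin{equation}
\label{eqorbits}
\PP^1 \times U \to \cY_\CC
\end{equation}
for a neighbourhood $U$ of $y$. The image $F$ of $\PP^1 \times \{y\}$ projects isomorphically onto a line or a smooth conic in each factor.

Let $P$ be the identity component of the stabilizer of $y$ in the product of the groups $\mathrm{PGL}_{m+1}(\RR)$ and $\mathrm{SO}(m+1,1)$ of the factors. Its complexification has an open orbit in $\cY_\CC$. In a projective space this is the complement of $y$, and in a quadric it is the complement of the tangent hyperplane at $y$. The curve $F \setminus \{y\}$ lies in the open orbit. By Kleiman's transversality theorem, $F$ is disjoint from $g^{-1}\Sigma$ for all $g$ in a dense subset of $P$. The vectors $g_\ast V(y)$ for these $g$ span $T_y Y$, because $V(y)$ has a non-zero component in each factor. After conjugating by $g$, it remains to construct $f$ under the assumption $F \cap \Sigma = \emptyset$.

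Let $Y^0 \subset \cY_\CC$ be the invariant affine open set obtained by removing, in each factor, the quadric $\sum x_i^2 = 0$ of the projective space or the hyperplane at infinity of the sphere. It contains $Y$. Choose a polynomial $u$ of weight $1$ on $Y^0$ with $u(y) \neq 0$. Then $\Omega = \{u \bar u \neq 0\} \subset Y^0$ is equivariantly isomorphic to $\CC^\ast \times (\Omega \cap \{u = 1\})$. The points of $\Omega$ whose orbits meet $\Sigma$ form an invariant constructible set. By \eqref{eqorbits} this set misses a neighbourhood of $y$, so its Zariski closure misses $y$. Hence some invariant regular function on $\Omega$ vanishes on $\Sigma \cap \Omega$ but not at $y$. We multiply it by its conjugate and by a high power of $u \bar u$. The result is a real invariant polynomial that vanishes on $\Sigma \cap Y^0$ but not at $y$, and a sufficiently high power of it lies in $I$.
\end{proof}

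\begin{cor}
If $X$ is covered by large charts and $\dim X \geq 2$, then $\Aut(X)$ acts transitively on $X$.
\end{cor}
\begin{proof}
By Proposition \ref{propspan}, Lemma \ref{lemextend} for $v = i$, and \eqref{eqderivative}, all orbits are open.
\end{proof}

\section{Generating a submodule}
\label{secsubmod}

Let $H$ be a closed subgroup of $\Diff(X)$ and let $\hh$ be the set of smooth vector fields whose flows lie in $H$. If $g_s$, $s \geq 0$, is a $\cont^1$-path in $H$ with $g_0 = \id$, then $(g_{s/j})^j$ converges in $\cont^\infty$ to the flow of $\dot g_0$. So $\dot g_0 \in \hh$. Applied to products and commutators of flows, this shows as usual that $\hh$ is a closed Lie algebra. It is invariant under $H$.

\begin{definition}
An \emph{$H$-tube} is an open set $N \subseteq X$ with a smooth free action of $S^1$, generated by $V$, such that $\im(v) V \in \hh$ for all $v \in \cont^\infty_c(N, \CC)$ of weight $0$ or $1$.
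\end{definition}

The next definition adapts the compatible pairs of \cite{KK} to circles.

\begin{definition}
The generators $(V, W)$ of two smooth actions of $S^1$ on open subsets of $X$ are \emph{compatible at $x$} if
\begin{itemize}
\item the two orbits through $x$ are free, meet only in $x$, and are not tangent there, and
\item there is a germ $h$ of a real smooth function at $x$ with $W(h) = 0$, $V(V(h)) = -h$ and $V(h)(x) \neq 0$.
\end{itemize}
\end{definition}

\begin{proposition}
\label{propmodule}
If the generators $(V,W)$ of two $H$-tubes are compatible at $x$, then $\cont_c^\infty(U) \cdot W \subseteq \hh$ for some neighbourhood $U$ of $x$.
\end{proposition}
\begin{proof}
Choose invariant neighbourhoods $N_V = D_V \times S^1$ and $N_W = D_W \times S^1$ of the two orbits, where $D_V$ and $D_W$ are transversal discs through $x$. By its two differential equations, the germ $h$ extends to a function $h_V = a \cos\theta + b \sin\theta$ on $N_V$, with $a, b \in \cont^\infty(D_V)$, and to an invariant function $h_W$ on $N_W$.

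If the discs are small, then $U = N_V \cap N_W$ is an arbitrarily small neighbourhood of $x$. We may therefore assume that $h_V = h_W = h$ and $V(h) \neq 0$ on $U$, and that the two projections define an embedding $U \to D_V \times D_W$. This embedding is proper.

For $f \in \cont_c^\infty(D_V)$ and $g \in \cont_c^\infty(D_W)$, the four vector fields on the left-hand side of the Kaliman--Kutzschebauch formula
\[
[f h_V V, \, g W] - [f V, \, g h_W W] = - f g \, V(h) \, W
\]
belong to $\hh$. Every function in $\cont_c^\infty(U)$ extends to a function in $\cont_c^\infty(D_V \times D_W)$, and is therefore a $\cont^\infty$-limit of sums of products $fg$. Since $\hh$ is closed and $V(h) \neq 0$ on $U$, the claim follows.
\end{proof}

\begin{lemma}
\label{lempairs}
Let $Y$ be a homogeneous space of a compact connected Lie group $K$, with $\dim Y \geq 3$. There are finitely many pairs $(V_i, W_i)$ of generators of circle actions, and a non-empty open subset of $Y$ on which all pairs are compatible and the $W_i$ span the tangent space.
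\end{lemma}
\begin{proof}
We may assume that $K$ acts effectively. Suppose first that its rank is at least two. Choose circle subgroups whose generators $W_i$ span the Lie algebra of $K$. Each of them is the second factor of a torus $S^1 \times S^1 \subseteq K$, and we let $V_i$ generate the first factor. This torus acts freely on a dense open set. There the pair is compatible, with $h = \sin\theta_1$ in a local trivialization centred at the given point.

If $K$ has rank one, then $Y = K/\Gamma$ with $\Gamma$ finite and $K = \mathrm{SU}(2)$ or $\mathrm{SO}(3)$. In the first case $-1 \notin \Gamma$, so $\Gamma$ is cyclic.  A maximal torus containing $\Gamma$ then acts from the right, and we may enlarge $K$ to a group of rank two.

Now let $K = \mathrm{SO}(3)$. A general orthonormal pair $(e, e')$ in $\RR^3$ satisfies $\langle \gamma e, e' \rangle \neq 0$ for all $\gamma \in \Gamma \setminus \{1\}$. Let $V$ and $W$ generate the rotations about $e$ and $e'$. If two such rotations $\rho$ and $\rho'$ satisfy $\rho\Gamma = \rho'\Gamma$, then $\gamma = \rho'^{-1} \rho \in \Gamma$ has $\langle \gamma e, e' \rangle = 0$, and hence $\rho = \rho' = 1$. So the orbits through the base point are free and meet only once. The function $h(g) = \langle e', g(e \times e') \rangle$ on $K$ provides the required germ. The same argument applies at nearby points. We take three such pairs with linearly independent vectors $e'$.
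\end{proof}

\section{Density Property}
\label{secdensity}

We state the criterion so that it serves for both approximation theorems. Given a circle action on $Y$ and an invariant function $f$, we write $Y_f$ for the set of points with trivial stabilizer at which $f \neq 0$.

\begin{proposition}
\label{propcriterion}
Let $\dim X \geq 3$ and let $H \subseteq \Diff(X)$ be a closed subgroup. Assume that $X$ is covered by open sets, each identified with $Y \setminus \Sigma$ for a standard model $Y$ and a thin ideal $I$, such that $Y_f$ is an $H$-tube for every circle action on $Y$ and every invariant $f \in I$. Then $H \supseteq \Diff_0(X)$.

The same holds if $X = Y$ is a homogeneous space of a compact connected Lie group and these sets are $H$-tubes for $I = \cR(Y)$.
\end{proposition}
\begin{proof}
The generators of $H$-tubes span the tangent space in every point, by Proposition \ref{propspan}(2) or by homogeneity. Hence $\hh$ spans as well, and $H$ acts transitively on $X$. Consider the $H$-invariant submodule
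\[
\mathfrak{m} = \{ \xi : \cont^\infty(X) \cdot \xi \subseteq \hh \}.
\]
In one of the charts, choose pairs $(V_i, W_i)$ as in Lemma \ref{lempairs}. Each of these finitely many actions has a non-zero invariant in $I$, by Proposition \ref{propspan}(1). The open set of Lemma \ref{lempairs} contains a point $x$ at which none of these invariants vanishes. By Proposition \ref{propmodule}, $\mathfrak{m}$ spans $T_x X$. By transitivity it spans every tangent space, and a partition of unity shows that it contains all smooth vector fields. So $H$ contains all flows. Their compositions are dense in $\Diff_0(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdensity}]
Let $H$ be the closure of $\Aut(X)$. Let $\varphi \colon X \to Y$ be a large chart, or the identity in the homogeneous case, and let $f \in I$ be invariant under a circle action. By Lemmas \ref{lemtwist} and \ref{lemextend}, the vector field $fV$ extends smoothly to $X$, and
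\[
(\im(v') \circ \varphi) \cdot f V \in \hh
\]
for every polynomial $v'$ of weight $0$ or $1$. If $v \in \cont_c^\infty(Y_f, \CC)$ has such a weight, we approximate $v/f$ by polynomials $v'$ of the same weight and obtain $\im(v) V \in \hh$. So $Y_f$ is an $H$-tube, and Proposition \ref{propcriterion} applies.
\end{proof}

Corollary \ref{corexamples} follows from Lemma \ref{lemexamples} and the fact that $X_{p,1}$ is homogeneous under $\mathrm{U}(2)$.

\begin{proof}[Proof of Theorem \ref{thmfinite}]
Let $H$ be the closed subgroup of those smooth diffeomorphisms of $X = X_{p,q}$ that are $\cont^k$-limits of birational $\cont^k$-diffeomorphisms. We use the two charts of Lemma \ref{lemrational}, and by symmetry we only consider $\psi$ from \eqref{eqpsi}. Let $I$ be the thin ideal of the circle $\{z' = 0\}$ in $Y = S^3$, and put $r = |z| = |z'|$.

Let $f \in I$ be invariant under a circle action on $Y$, and let $v \in \cont_c^\infty(Y_f, \CC)$ have weight $0$ or $1$, with $|v| < 1$. For any $N$ we can write $v = \lim f^N v_j$ with polynomials $v_j$ of the same weight that converge in $\cont^\infty$. Put $\Phi_j = \Phi_{f^N v_j}$ for large $j$.

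The derivatives of $\Phi_j^{\pm 1} - \id$ up to order $k$ are $O(r^{N-k})$, uniformly in $j$. The derivatives of $\psi$ and $\psi^{-1}$ up to order $k+1$ are $O(r^{-k-1})$. By the chain rule, if $N$ is large in terms of $k$, then the derivatives of $\psi^{-1} \Phi_j^{\pm 1} \psi - \id$ up to order $k$ are $O(r)$, uniformly in $j$. Hence $\psi^{-1} \Phi_j \psi$ extends by the identity on $\{z = 0\}$ to a birational $\cont^k$-diffeomorphism of $X$, and these maps converge in $\cont^k$ to $\psi^{-1} \Phi_v \psi$. So the latter lies in $H$. By \eqref{eqderivative}, $Y_f$ is an $H$-tube, and Proposition \ref{propcriterion} applies.
\end{proof}

\section{Chains of fibrations}
\label{secchains}

In this section all varieties are projective and geometrically irreducible. Varieties, divisors and maps are defined over $\RR$ unless stated otherwise, and the minimal model program (MMP) is run over $\RR$, see \cite{Ko2, Pr}. A \emph{rational fibration} is a surjective morphism onto a normal variety of positive dimension whose general fibre is irreducible, of positive dimension, and rational over $\CC$.

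Let $\cX$ be a smooth threefold or a surface with Du Val singularities. A \emph{threshold divisor} on $\cX$ is a $\QQ$-divisor $D = K_\cX + A$, with $A$ ample, that is pseudoeffective but not big. We write $k(D) \subseteq \RR(\cX)$ for the field generated by the quotients of sections of $mD$, for all sufficiently divisible $m$. If $K_\cX$ is not pseudoeffective, then threshold divisors exist, since pseudoeffective thresholds are rational \cite[Corollary 1.1.7]{BCHM}.

\begin{lemma}
\label{lemthreshold}
A threshold divisor $D$ is $\QQ$-effective. Moreover, there is a sequence $\cX \dashrightarrow \cZ$ of steps of the MMP such that either $k(D) = \RR$ and $-K_\cZ$ is nef and big, or $k(D) = \RR(\cB)$ for a rational fibration $\cZ \to \cB$.
\end{lemma}
\begin{proof}
Run the MMP with scaling of $A$, and let $\cZ$ be the first model on which $D$ is nef. All previous steps are $D$-negative, so they do not change the sections of multiples of $D$. The divisor $K_\cZ + (1+\varepsilon) A_\cZ$ is nef and big for small $\varepsilon > 0$. By the base point free theorem, $D_\cZ$ is semiample. It defines a morphism $\cZ \to \cB$ with connected fibres, with $\RR(\cB) = k(D)$ and $\dim \cB < \dim \cZ$. On a general fibre we have $K_\cZ + (1+\varepsilon) A_\cZ \equiv -\varepsilon K_\cZ$, so $-K_\cZ$ is nef and big there. If $\dim \cB > 0$, this fibre is a conic or a smooth weak del Pezzo surface.
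\end{proof}

\begin{lemma}
\label{lemchain}
Given rational fibrations $\cX \to \cB$ and $\cX \to \cB'$, there are threshold divisors $D_0, \dots, D_{2r}$ with
\[
\RR(\cB) \subseteq k(D_0) \subseteq k(D_1) \supseteq k(D_2) \subseteq \dots \supseteq k(D_{2r}) \supseteq \RR(\cB').
\]
\end{lemma}
\begin{proof}
Denote the first fibration by $\pi$. Choose an ample $\QQ$-divisor $A$ on $\cX$ such that $K_\cX + A$ restricts to a threshold divisor on the generic fibre. This restriction is $\QQ$-effective, so $K_\cX + A + \pi^\ast L$ is $\QQ$-effective for a sufficiently ample $L$ on $\cB$. Put $A_0 = A + 2\pi^\ast L$. Then $K_\cX + A_0$ is a threshold divisor whose field contains $\RR(\cB)$. Define $A_1$ in the same way from $\cB'$.

The set of $(a,b) \in \RR_{\geq 0}^2$ for which $K_\cX + a A_0 + b A_1$ is pseudoeffective does not contain the origin. By \cite[Corollary 1.1.5]{BCHM} it is locally a rational polyhedron. The non-big divisors in it therefore form a polygonal path with finitely many rational vertices, which joins $(1,0)$ to $(0,1)$. Let $D_0, D_2, \dots, D_{2r}$ be the vertices and let $D_1, D_3, \dots$ be the midpoints of the edges. All of them are $\QQ$-effective, so $2 D_{2i+1} = D_{2i} + D_{2i+2}$ gives the required inclusions.
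\end{proof}

We now recall two theorems of Koll\'ar. For a terminal threefold $\cZ$, let $\overline{\cZ(\RR)}$ be the space obtained from $\cZ(\RR)$ by discarding isolated points and separating the local branches at the singular points. A real point of a surface has \emph{type} $A^+_{m-1}$ if it is real-analytically equivalent to $x^2 + y^2 = z^m$.

\begin{theorem}[{\cite[Theorems 1.2, 1.10, 1.11]{Ko2}}]
\label{thmmmp}
Let $\cX$ be a smooth threefold with $\cX(\RR)$ orientable, and let $\cX \dashrightarrow \cZ$ be a sequence of steps of the MMP. This map is regular along $\cX(\RR)$, and $K_\cZ$ is Cartier along $\cZ(\RR)$. The space $\overline{\cZ(\RR)}$ is a $3$-manifold, from which $\cX(\RR)$ is obtained by connected sums of components and connected sums with copies of $\RP^3$ and $S^1 \times S^2$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 8.1]{Ko3}, see also \cite{CM}}]
\label{thmconic}
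In the situation of Theorem \ref{thmmmp}, let $\cZ \to \cS$ be a Mori fibre space over a surface, and let $M \neq S^3, \RP^3$ be a component of $\overline{\cZ(\RR)}$ that is an irreducible $3$-manifold. Then one of the following holds.
\begin{enumerate}
\item $M$ has a Seifert fibration such that $\cS$ has a point of type $A^+_{m-1}$ whenever there is a fibre of multiplicity $m \geq 3$.
\item $M$ is a lens space and $\cS$ has a point of type $A^+_{m-1}$, where $m = |\pi_1(M)|$.
\end{enumerate}
\end{theorem}

The surface $\cS$ in this theorem has only Du Val singularities, by Mori and Prokhorov \cite[Theorem 1.2.7]{MP}.

\begin{lemma}
\label{lemfano}
Only finitely many closed $3$-manifolds occur as components of $\overline{\cZ(\RR)}$, where $\cZ$ is a terminal threefold with $-K_\cZ$ nef and big.
\end{lemma}
\begin{proof}
The complex threefolds $\cZ_\CC$ form a bounded family \cite[Theorem 1.1]{Bi}, see also \cite{KMMT}. So they carry very ample divisors $L$, defined over $\CC$, for which $K_\cZ^2 \cdot L$ and $(-K_\cZ)^3$ take only finitely many values. By Siu's criterion, $-N K_\cZ - L$ is big as soon as $N (-K_\cZ)^3 > 3 K_\cZ^2 \cdot L$, and one $N$ works for all $\cZ$. The divisor $L + \bar L$ is very ample and defined over $\RR$. Since $-2N K_\cZ - (L + \bar L)$ is big, its degree is at most $(2N)^3 (-K_\cZ)^3$. Hence $\cZ(\RR)$ is defined by real equations of bounded degree in a projective space of bounded dimension. By Hardt's triviality theorem \cite[Section 9.3]{BCR}, such sets have finitely many semialgebraic homeomorphism types.
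\end{proof}

We let $\cE$ consist of these manifolds, of $S^3$, and of the lens spaces with fundamental group of order at most $9$.

The persistence of points of type $A^+$ in the next proof is also used in \cite{Ko3, CM}.

\begin{lemma}
\label{lemsurface}
Let $\cS$ be a Du Val surface with a point $s$ of type $A^+_{m-1}$, where $m \geq 10$. Then all rational fibrations of $\cS$ define the same subfield of $\RR(\cS)$.
\end{lemma}
\begin{proof}
We first show that every birational step $\cS \to \cS'$ of the MMP is an isomorphism near $s$. In the minimal resolution of $\cS_\CC$, the point $s$ is replaced by a chain $E_1, \dots, E_{m-1}$ of $(-2)$-curves. Conjugation exchanges $x + iy$ and $x - iy$, and so it maps $E_i$ to $E_{m-i}$. Suppose that a contracted complex curve passes through $s$. Its strict transform $C$ is a $(-1)$-curve that meets some $E_i$, and $\bar C$ meets $E_{m-i}$. We may assume $i \leq m-i$. Put
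\[
Z = \begin{cases}
C + E_i + E_{i+1} + \dots + E_{m-i} + \bar C & \text{if } C \neq \bar C, \\
2C + E_i + E_{m-i} & \text{if } C = \bar C \text{ and } 2i < m, \\
2C + E_{i-1} + 2E_i + E_{i+1} & \text{if } C = \bar C \text{ and } 2i = m.
\end{cases}
\]
In each case $Z^2 \geq 0$. This is impossible, because $Z$ is contracted to a point of $\cS'$.

Suppose now that $k(D) = \RR$ for a threshold divisor $D$ on $\cS$. Lemma \ref{lemthreshold} yields a Du Val surface with nef and big anticanonical divisor, which still contains the singular point $s$. Its minimal resolution has Picard number at most $9$ over $\CC$. Hence $m - 1 \leq 8$, a contradiction.

So all fields in a chain as in Lemma \ref{lemchain} have transcendence degree one. They are algebraically closed in $\RR(\cS)$, and therefore they are equal.
\end{proof}

\begin{definition}
Let $X$ be a real algebraic manifold of dimension three. A subfield of $\RR(X)$ is \emph{admissible} if it is the function field of the base of a rational fibration of some completion of $X$.
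\end{definition}

An admissible field is algebraically closed in $\RR(X)$ and has transcendence degree one or two. The group $\Aut(X)$ permutes the admissible fields.

\begin{proposition}
\label{propsmallest}
Let $X$ be diffeomorphic to a manifold $M$ as in Theorem \ref{thmtop}, and assume that the canonical divisor of a completion is not pseudoeffective. Then there is an admissible field that is contained in all others. In particular, it is invariant under $\Aut(X)$.
\end{proposition}
\begin{proof}
Let $\cX \dashrightarrow \cZ$ be any sequence of steps of the MMP that starts from a completion of $X$. By Theorem \ref{thmmmp} and the uniqueness of the prime decomposition, $M$ is a component of $\overline{\cZ(\RR)}$. Since $M \notin \cE$, the divisor $-K_\cZ$ is not nef and big.

\emph{Step 1: Admissible fields exist, and any two are joined by a chain of admissible fields in which consecutive members are nested.} Let $D$ be a threshold divisor on a completion $\cX$. The first case of Lemma \ref{lemthreshold} has just been excluded, so $k(D) = \RR(\cB)$ for a rational fibration $\cZ \to \cB$. The map $\cX \dashrightarrow \cB$ is regular along $X$ by Theorem \ref{thmmmp}. It thus becomes a morphism on another completion, and $k(D)$ is admissible. Two admissible fields come from rational fibrations of a common completion, and we apply Lemma \ref{lemchain} there.

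\emph{Step 2: An admissible field of transcendence degree two contains at most one admissible field of transcendence degree one.} Suppose that $\RR(\cB)$ contains $\RR(\cB_1)$ and $\RR(\cB_2)$, where the three fields come from rational fibrations of one completion $\cX$. Let $\cX \to \cS_0$ be the Stein factorization of $\cX \to \cB \times \cB_1 \times \cB_2$. Then $\cS_0$ is a surface birational to $\cB$. The MMP of $\cX$ over $\cS_0$ ends with a Mori fibre space $\cZ \to \cS$, where $\cS \to \cS_0$ is a birational morphism. By Theorem \ref{thmconic} and the assumptions on $M$, the Du Val surface $\cS$ has a point of type $A^+_{m-1}$ with $m \geq 10$. The general fibres of the morphisms $\cS \to \cB_i$ are dominated by rational surfaces, so these morphisms are rational fibrations. Lemma \ref{lemsurface} gives $\RR(\cB_1) = \RR(\cB_2)$.

If all admissible fields have transcendence degree two, they are equal by Step 1. Otherwise, let $k_1$ be admissible of transcendence degree one. If one member of a chain contains $k_1$, then so does the next: it is either at least as large, or it is a smaller admissible field and equals $k_1$ by Step 2. By Step 1, every admissible field contains $k_1$.
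\end{proof}

\section{Geometric Consequences}
\label{secgeom}

\begin{proof}[Proof of Theorem \ref{thmtop}]
Let $X$ be diffeomorphic to $M$, with completion $\cX$. If $K_\cX$ is pseudoeffective, then $H^0(\cX, mK_\cX) \neq 0$ for some $m > 0$, by the MMP and Miyaoka's non-vanishing theorem \cite{Mi}. This is a finite-dimensional space of smooth tensor fields on $X$. It is invariant under $\Aut(X)$, and hence under its closure. It is not invariant under $\Diff_0(X)$, since diffeomorphisms supported in disjoint balls produce infinitely many linearly independent tensor fields from a given one.

Otherwise, Proposition \ref{propsmallest} gives an invariant fibration. The tangent spaces of its fibres define a distribution of rank one or two on a dense open set $U \subseteq X$. For $g \in \Aut(X)$, the differential $dg_x$ respects this distribution whenever $x$ and $g(x)$ lie in $U$. This property passes to $\cont^1$-limits. It fails for some $g \in \Diff_0(X)$, as this group is transitive on non-zero tangent vectors.
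\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlens}]
Choose $p_0$ at least as large as the order of every finite fundamental group of a manifold in $\cE$. By Lemmas \ref{lemrational} and \ref{lemseifert}, Proposition \ref{propsmallest} applies to $X = X_{p,q}$. The function $t$ is regular on $X$. By \eqref{eqconics}, $\RR(X)$ is the function field of a product of two conics over $\RR(t)$. So $\RR(t)$ is admissible of transcendence degree one, and it must be the smallest admissible field.

Hence every $g \in \Aut(X)$ satisfies $t \circ g = \mu(t)$ for a real M\"obius transformation $\mu$. It preserves $t(X) = [0,1]$. It also preserves the kernel of the map of Brauer groups $\Br \RR(t) \to \Br \RR(X)$. By Witt's theorem on function fields of conics, applied twice, this kernel is generated by the quaternion algebras $(-1,t)$ and $(-1,1-t)$. The points where one of them ramifies are $0$, $1$ and $\infty$. So $\mu$ permutes $0$ and $1$ and fixes $\infty$, that is, $\mu(t) = t$ or $\mu(t) = 1-t$. In both cases $g$ preserves $t(1-t) = |zw|^2$.
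\end{proof}

By Lemma \ref{lemrational}, every point of $X_{p,q}$ has a Zariski neighbourhood isomorphic to an open subset of $S^3$. The obstruction is thus global. It also shows that in Theorem \ref{thmdensity} one cannot drop the requirement that a large chart be regular on all of $X$.

For the manifolds of Theorem \ref{thmdensity}, on the other hand, the theorem of Huisman and Mangolte does extend.

\begin{cor}
If $X$ is as in Theorem \ref{thmdensity}, then $\Aut(X)$ acts $m$-transitively on $X$ for every $m$.
\end{cor}
\begin{proof}
In one chart, choose circle actions whose generators span the tangent spaces, together with non-zero invariants in $I$. Take $m$ general points, so that none of these invariants vanishes at them and no two lie on a common circle orbit. Invariant polynomials separate the orbits of a compact group. By Lemma \ref{lemextend} we can therefore move each point in every direction while fixing the others, so this $m$-tuple has an open orbit. By the density property, every orbit of $m$-tuples of distinct points is dense and hence meets the open one.
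\end{proof}

Finally, rationality is not necessary for density either. The following examples were used by Popov \cite{Po} in the study of affine varieties.

\begin{cor}
There are real algebraic manifolds with the density property that are not stably rational, even over $\CC$.
\end{cor}
\begin{proof}
By Saltman \cite{Sa}, there is a finite group $\Gamma \subset \mathrm{SU}(N)$ for which $\CC^N/\Gamma$ is not stably rational. This quotient is stably birational to $\mathrm{SL}_N(\CC)/\Gamma$, which is the complexification of the homogeneous space $\mathrm{SU}(N)/\Gamma$. The latter has the density property by Theorem \ref{thmdensity}.
\end{proof}

\end{document}
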